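\documentclass{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\reel}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\Dir}{\mathsf{D}}
\let\wt\widetilde
\let\ov\overline
\let\eps\varepsilon

\begin{document}

\title[$L^2$ complexes and irregular singularities]{$L^2$ complexes and connections with irregular singularities on complex spaces}
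\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a reduced complex space of any dimension, we prove that the $L^2$ complex of a $\sqrt{-1}\RR$-wild harmonic bundle is the de~Rham complex of the minimal extension of its meromorphic connection. The singular locus is arbitrary and turning points are allowed. The result holds for every hermitian metric on the space, for which we also prove the $L^2$ Stokes formula, and for a class of complete metrics containing those of Poincar\'e type. It follows that the de~Rham cohomology of any simple holonomic $\cD$-module on projective space is a space of $L^2$ harmonic forms for the Fubini--Study metric.
\end{abstract}
\subjclass[2020]{32C38, 32S40, 32S60, 58A14}
\keywords{Wild harmonic bundle, irregular singularity, minimal extension, Poincar\'e lemma, Stokes formula}
\maketitle

\section{Statement of the results}\label{sec:statement}

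Let $X$ be a reduced complex space of pure dimension $n$, let $Z\subset X$ be a nowhere dense closed analytic subset containing the singular locus, and put $X^*=X-Z$. Let $(E,\nabla)$ be a flat bundle on $X^*$ with a pluriharmonic metric $h$. We assume throughout that this harmonic bundle is \emph{$\sqrt{-1}\RR$-wild} along $Z$, in the sense of T.~Mochizuki \cite{Moc11}. This means that, locally on $X$ and after a projective modification, it is a good wild harmonic bundle along a normal crossing divisor, and that the residues of its Higgs field have purely imaginary eigenvalues. The three consequences of this assumption which we use are listed in \S\ref{subsec:wild}. The dual bundle $E^\vee$ satisfies the same assumption.

The sections of moderate growth define a meromorphic connection $\cM$, which may be irregular and may have turning points. In any local embedding of $X$ into a manifold, $\cM$ has a \emph{minimal extension} $\cM_{\min}$, a holonomic $\cD$-module without nonzero submodule or quotient supported on $Z$. Its de~Rham complex $\DR(\cM_{\min})$ does not depend on the embedding, once it is shifted so that its restriction to $X^*$ sits in degree $0$. Every simple holonomic $\cD$-module on a projective manifold is obtained in this way, by Mochizuki's extension \cite[th.~16.2.4]{Moc11} of the existence theorem of C.~Sabbah \cite{Sab99}.

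Given a hermitian metric $\omega$ on $X^*$, let $\cL^\bullet_{(2)}(E,\omega)$ be the following complex of sheaves on $X$. Its sections on an open set $V$ are the $E$-valued forms $u$ on $V\cap X^*$ such that $u$ and the current $\nabla u$ are $L^2$ near every point of $V$. A \emph{test form} is a $C^\infty$ form with compact support in $X^*$. We say that $\omega$ has the \emph{Stokes property} if every section of $\cL^\bullet_{(2)}(E,\omega)$ with compact support in $X$ is a limit of test forms for the graph norm $\|u\|+\|\nabla u\|$.

Denote by $\omega_X$ a hermitian metric on $X$, that is, a metric locally induced by an embedding into a hermitian manifold. It is not complete along $Z$. We call $\omega$ \emph{admissible} if, near every point of $X$,
\begin{enumerate}[({A}1)]
\item
$\omega$ is quasi-isometric to a K\"ahler metric of the form $d\eta$, with $|\eta|_\omega$ bounded;
\item
$C^{-1}\omega_X\leq\omega\leq C\dist(\cdot,Z)^{-C}\omega_X$ for some constant $C>0$.
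\end{enumerate}
The metric $\omega_X$ is admissible. So is a metric of Poincar\'e type, when $X$ is smooth and $Z$ has normal crossings. The latter is also \emph{complete along $Z$}: curves tending to a point of $Z$ have infinite length. For an admissible metric, this implies the Stokes property, by the usual cut-off argument.

When $X$ is a curve and $\omega$ is of Poincar\'e type, the $L^2$ complex was identified with $\DR(\cM_{\min})$ by Sabbah \cite[th.~1.2]{Sab99}, after Zucker \cite{Zuc79} in the regular case. A twistor version, still on curves, is given in \cite{Moc11}. In higher dimension, the results in the literature concern \emph{regular singularities}. Metrics of Poincar\'e type are treated in \cite{CKS87,KK87} for variations of Hodge structure, and in \cite{Moc22} for tame harmonic bundles. On singular spaces, suitable complete metrics were constructed by Saper \cite{Sap92} for isolated singularities and constant coefficients, and by Shentu and Zhao \cite{SZ21} for arbitrary singularities and a class of tame coefficients. For $\omega_X$ and constant coefficients, the question was raised by Cheeger, Goresky and MacPherson \cite{CGM82}. Ohsawa \cite{Ohs91} answered it for isolated singularities, and the Stokes formula in that case is discussed in \cite{GL02}.

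\medskip
We prove the following, with no condition on the dimension, on the singularities of $(X,Z)$, or on the irregularity of the connection.

\begin{theorem}[$L^2$ Stokes formula]\label{th:stokes}
Every hermitian metric $\omega_X$ on $X$ has the Stokes property for $(E,\nabla,h)$.
\end{theorem}

\begin{theorem}[$L^2$ Poincar\'e lemma]\label{th:poincare}
Let $\omega$ be either a hermitian metric on $X$, or an admissible metric which is complete along $Z$. There is a canonical isomorphism $\cL^\bullet_{(2)}(E,\omega)\simeq\DR(\cM_{\min})$ in $D^b(\CC_X)$.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item
The theorems include the regular case, and the proofs do not use it. The irregular case differs from it in two respects. First, $\DR(\cM_{\min})$ need not be an intersection complex, so it is not characterized by vanishing conditions. Second, the norms of horizontal sections vary exponentially along the strata, so that $h$ is in general not quasi-isometric to a product along them.
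\item
The condition on the residues cannot be dropped. On the disc, take the trivial connection and $h=|z|^{2a}$, with $0<a<1$. The form $dz/z$ is $L^2$, closed and not exact, although $\cM_{\min}=\cO$. The constant section of the dual bundle is $L^2$ for $\omega_X$, and the Stokes formula fails for the product of the two.
\item
Condition (A1) cannot be dropped either. A metric of Poincar\'e type on the blow-up of $\CC^2$ at the origin is complete along the origin and satisfies (A2), but it computes the cohomology of the blow-up.
\item
The proof of theorem \ref{th:poincare} applies to any admissible metric having the Stokes property for $E$ and $E^\vee$. We do not decide whether this property holds, with irregular coefficients, for every admissible metric.
\end{enumerate}
\end{remarks}

\begin{corollary}
Let $\cM_{\min}$ be a simple holonomic $\cD$-module on $\mathbf P^N$ with support $X$, let $h$ be its harmonic metric and let $\omega$ be the Fubini--Study metric. Then $H^k(X,\DR(\cM_{\min}))$ is isomorphic to the space of $L^2$ forms $u$ of degree $k$ on $X^*$ which satisfy $\nabla u=\nabla^*u=0$, with no boundary condition. The product with $\omega^k$ maps the space in degree $n-k$ bijectively onto the space in degree $n+k$.
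\end{corollary}

\begin{proof}
The sheaves $\cL^k_{(2)}$ are fine. By theorem \ref{th:poincare}, the global $L^2$ complex computes $H^\bullet(X,\DR(\cM_{\min}))$. This is finite dimensional, so $\nabla$ has closed range. By theorem \ref{th:stokes}, the Hilbert adjoint of $\nabla$ is the maximal extension of its formal adjoint. The first assertion follows.

Let $\Theta$ be a complete K\"ahler metric on the quasi-projective manifold $X^*$, and let $\Delta_j$ be the Laplacian for $\omega_j=\omega+\Theta/j$. By the K\"ahler identities and completeness, $(1+\Delta_j)^{-1}$ commutes with $\omega_j\wedge{}$. If $\gamma$ is a test form and $v_j=(1+\Delta_j)^{-1}\gamma$, the $\omega_j$-norms of $v_j$, $\nabla v_j$, $\nabla^*v_j$, $\nabla^*\nabla v_j$ and $\nabla\nabla^*v_j$ are bounded. As the domains of $\nabla$ and $\nabla^*$ for $\omega$ are both maximal, any local weak limit of the $v_j$ lies in the domain of $\Delta$, and so equals $(1+\Delta)^{-1}\gamma$. Hence $(1+\Delta)^{-1}$ commutes with $\omega\wedge{}$. The product with $\omega^k$ is bijective between $L^2$ forms of degrees $n-k$ and $n+k$, which gives the second assertion.
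\end{proof}

The main tool is developed in \S\ref{sec:variation}. When a K\"ahler metric is approximated by complete ones, as in \cite{Ohs91}, the corresponding $L^2$ complexes are homotopy equivalent \emph{with uniform bounds}. This allows us to carry estimates from a model metric on a resolution over to the given metric.

\section{Preliminaries}\label{sec:prelim}

\subsection{}\label{subsec:wild}
We work locally. Thus $X$ is a closed subspace of a ball of $\CC^N$, which we shrink when necessary, and $\omega_X$ is induced by the Euclidean metric. The signs $\lesssim$ and $\asymp$ denote inequalities up to constant factors, and $dd^c=i\partial\ov\partial$.

By Hironaka's theorems, we can choose a holomorphic function $f$ and a sequence of blow-ups $\pi:Y\to X$ as follows. The zero set of $f$ is nowhere dense and contains $Z$, and $|f|<1$. The centres of $\pi$ lie over $f^{-1}(0)$, and $\pi$ factors through the modification mentioned in \S\ref{sec:statement}. Finally, $Y$ is smooth and $D=(f\circ\pi)^{-1}(0)$ has simple normal crossings, with components $D_i$. We put $D_J=\bigcap_{i\in J}D_i$ and $D_\emptyset=Y$.

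Let $U=X-f^{-1}(0)=Y-D$. As $X^*-U$ has zero capacity in $X^*$, every test form is a limit, for the graph norm, of test forms supported in $U$. Hence neither the $L^2$ complex nor the Stokes property changes when $X^*$ is replaced with $U$, and we make this replacement.

Let $\omega_{\log}$ be a hermitian metric on the logarithmic tangent bundle of $(Y,D)$, and let $\wt Y$ be the real blow-up of $Y$ along the $D_i$. At a point of $D$, take coordinates $w_1,\dots,w_n$ with $D=\{w_1\cdots w_\ell=0\}$. By a \emph{polar monomial} we mean a function $\ga$ on a local covering ramified along $D$, which is either zero or the product of a unit with $w^{-\mu}$, where $\mu\in\mathbf Q_{\geq0}^\ell-\{0\}$. The unit can be absorbed in a coordinate $w_i$ with $\mu_i>0$, without changing the other coordinates. We will use the following facts.
\begin{enumerate}[({W}1)]
\item
The holomorphic sections of $(E,\nabla)$ with moderate growth form a meromorphic bundle with connection $\cM_Y$ on $(Y,D)$. In its local bases, $h$ and $h^{-1}$ have moderate growth.
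\item
Near each point of $\partial\wt Y$ there are a horizontal basis $(e_i)$ and polar monomials $\ga_i$ with the following property. If $h_0$ is the metric for which the $e_i$ are orthogonal with norms $e^{\reel\ga_i}$, then $|f|^\eps h_0\lesssim h\lesssim|f|^{-\eps}h_0$ for every $\eps>0$.
\item
Near each point of $Y$, after ramification, the Higgs bundle decomposes as $(E,\theta)=\bigoplus_\ga(E_\ga,d\ga+\theta_\ga)$, where the $\ga$ are polar monomials. The projectors $\varpi_\ga$ and the forms $\theta_\ga$ are bounded with respect to $h$ and $\omega_{\log}$.
\end{enumerate}
These are results of \cite{Moc11}. For (W1) see theorems 7.4.3 and 11.7.2 there, and (W3) is the wild form of Simpson's main estimate (\S7.2). As for (W2), the filtered flat bundle given by theorem 7.4.3 is good, so its formal decomposition lifts to small multisectors (chapter 3). The condition on the residues says that the horizontal sections of the regular factors have growth order zero. Applying this to $E$ and to $E^\vee$ gives the two bounds. All three properties persist under further blow-ups.

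\subsection{}\label{subsec:AB}
Let $\cA$ be the direct image by $\pi$ of the complex of $C^\infty$ forms with values in $\cM_Y$ which are flat along $D$. Let $\cB$ be the direct image of the complex of currents with values in $\cM_Y$. Write $\cL=\cL^\bullet_{(2)}(E,\omega)$. By (A2) and (W1), we have inclusions of complexes of fine sheaves
\[
\cA\subset\cL\subset\cB.
\]
On $Y$, the flat forms compute $\DR(\cM_Y(!D))$ by \cite[prop.~3.2.2]{Moc14}, and the currents compute $\DR(\cM_Y)$. So $\cA\to\cB$ is obtained by applying $\DR$ to $\pi_+\cM_Y(!D)\to\pi_+\cM_Y$. As $\pi$ is an isomorphism outside $f^{-1}(0)$, this is the canonical morphism of holonomic modules $\cM(!f)\to\cM(*f)$, whose image is $\cM_{\min}$.

Call a complex $\cF$ perverse if $\cF[n]$ is so in the usual sense. Then $\cA$ and $\cB$ are perverse, and $\DR(\cM_{\min})$ is the perverse image of $\cA\to\cB$. Theorem \ref{th:poincare} therefore reduces to the following local statement:
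\begin{equation}\tag{$*$}\label{eq:star}
\text{$\cL$ is perverse, $\cA\to\cL$ is an epimorphism and $\cL\to\cB$ is a monomorphism.}
\end{equation}
Indeed, $\cL$ and $\DR(\cM_{\min})$ are then the same perverse subsheaf of $\cB$. Enlarging $f^{-1}(0)$ and $Y$ composes both embeddings with the same morphism. So the local isomorphisms do not depend on the choices, and they glue since perverse sheaves form a stack.

\subsection{}\label{subsec:generic}
Both theorems will be proved by showing that a closed set $\Xi\subset f^{-1}(0)$ of bad points is empty. Suppose it is not. Let $m$ be the least integer such that, near one of its points $y$, the set $\Xi$ is contained in an analytic set $S\subset f^{-1}(0)$ of dimension $m$. By minimality, we can move $y$ in $\Xi$, as little as we wish, so as to avoid any given analytic set of dimension $<m$. This can be repeated finitely many times, and we express it by saying that $y$ is \emph{generic}. In particular, we may assume that $S=\{z=0\}$ for coordinates $(s,z)\in\CC^m\times\CC^d$ centred at $y$. Put $p_k=(s,z_1,\dots,z_k)$ for $0\leq k\leq d$.

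\begin{lemma}\label{lem:coord}
Let $(X_\alpha)$ be an analytic stratification of $X$. For generic $y$, after a linear change of $z$, there are radii $r_0,\dots,r_d>0$ with the following property. Let $x\in X$ satisfy $|s|<r_0$ and $|z_i|\leq2r_i$ for all $i$. If $k=0$, or if $|z_k(x)|\geq r_k/2$, then $p_k$ is a submersion at $x$ on the stratum containing $x$, and on each $D_J$ at all points above $x$.
\end{lemma}

\begin{proof}
Let $\Sigma_k\subset X$ be the union of the images of the critical loci of $p_k$ on the $D_J$ and of the closures of its critical loci on the $X_\alpha$. These sets are analytic, and $\Sigma_0\subset\dots\subset\Sigma_d$.

We arrange, by descending induction on $k\geq1$, that $p_{k-1}$ is finite on $\Sigma_k$ at $y$. We already know that $p_k$ is finite on $\Sigma_k$ (for $k=d$ it is an embedding). Its image is an analytic germ in $\CC^m\times\CC^k$, which is nowhere dense by Sard's theorem. As $y$ is generic, this germ does not contain $\{0\}\times\CC^k$. After a linear change of $z_1,\dots,z_k$, it does not contain the $z_k$-axis, which is the required property. For $k=0$, the same argument gives $y\notin\Sigma_0$.

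It remains to choose $r_d,\dots,r_0$ in this order, each one small enough with respect to the preceding ones.
\end{proof}

\subsection{}\label{subsec:model}
We next construct a model metric, of the same kind as the distinguished metrics of \cite{SZ21}. There is a $\pi$-ample divisor $-\sum a_iD_i$ with all $a_i>0$. Hence the canonical section $\sigma$ of $\cO(\sum a_iD_i)$ has a smooth norm such that $dd^c\log|\sigma|^2$ extends to a K\"ahler form $\omega_Y$ on $Y$. Let $\sigma_i$ be the canonical section of $\cO(D_i)$. Scaling the norms and taking $\eps>0$ small, we get a function
\[
t=-\log|\sigma|^2+\eps\sum_i\log(-\log|\sigma_i|^2)\geq3
\]
such that $t\asymp1-\log|f|$ and $\omega_P=-dd^ct$ is of Poincar\'e type on $(Y,D)$. Put
\[
\psi=\frac1{\log t},\qquad\omega_\psi=dd^c\psi=\frac{\omega_P}{t\log^2t}+\frac{2+\log t}{t^2\log^3t}\,dt\wedge d^ct.
\]
The function $\psi$ extends continuously to $X$ by $0$. The forms $d\psi$ and $d\log\log t$ are bounded for $\omega_\psi$, so $\omega_\psi$ has a bounded primitive and is complete along $f^{-1}(0)$. We also have
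\begin{equation}\label{eq:model}
\omega_Y+t^{-2}\omega_{\log}\lesssim(t\log^2t)\,\omega_\psi\lesssim\omega_{\log}.
\end{equation}
We put $\omega^o=\omega_X+\omega_\psi$. It is admissible, and $t^{-4}\omega_{\log}\lesssim\omega^o\lesssim\omega_{\log}$.

We will often use the following remark. If $\omega\leq\omega'\leq\lambda\omega$, the densities $|u|^2dV$ computed with $\omega$ and with $\omega'$ differ by a factor at most $\lambda^n$.

\subsection{}\label{subsec:kahler}
Let $(M,\omega)$ be a complete K\"ahler manifold of dimension $n$, carrying a harmonic bundle $(E,\nabla,h)$. We equip $E$ with the metric $e^{-\varphi}h$, where $|dd^c\varphi|\leq\kappa$, and we put $\Dir=\nabla+\nabla^*$. Simpson's decomposition $\nabla=\nabla'+\nabla''$ for this metric is given by
\begin{equation}\label{eq:higgs}
\nabla''=\ov\partial_E+\theta+\tfrac12(\partial\varphi-\ov\partial\varphi),
\end{equation}
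where $(\ov\partial_E,\theta)$ is the Higgs structure defined by $h$. Thus $\nabla'^2=-\nabla''^2=\frac12\partial\ov\partial\varphi$ and $\nabla'\nabla''+\nabla''\nabla'=0$. The identities $\nabla'^*=i[\Lambda,\nabla'']$ and $\nabla''^*=-i[\Lambda,\nabla']$ hold for any metric on $E$ (see \cite[\S1]{Sim92}). They give $\Delta'=\Delta''$. They also show that the Laplacians of $\nabla$ and of $\nabla^c=\nabla''-\nabla'$ satisfy
\begin{equation}\label{eq:laplace}
\Delta=2\Delta''+O(\kappa),\qquad\Delta^c=2\Delta''+O(\kappa),
\end{equation}
where the error terms are operators of order zero.

\begin{lemma}\label{lem:basic}
Let $\Theta=d\eta$ be a bounded real $(1,1)$-form with $|\eta|\leq a$. For $u$ in the domain of $\Dir$ we have, with $C$ depending only on $n$,
\[
|\langle[\Theta\wedge{},\Lambda]u,u\rangle|\leq Ca\|u\|\bigl(\|\Dir u\|+\sqrt\kappa\,\|u\|\bigr).
\]
\end{lemma}

\begin{proof}
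By completeness we may assume that $u$ is a test form. The scalar product is $\langle\Theta\wedge\Lambda u,u\rangle-\langle\Theta\wedge u,\omega\wedge u\rangle$. In both terms, use
\[
\langle\Theta\wedge v,w\rangle=\langle\eta\wedge v,\nabla^*w\rangle+\langle\eta\wedge\nabla v,w\rangle.
\]
The commutators $[\nabla,\Lambda]$ and $[\nabla^*,\omega\wedge{}]$ are constant multiples of $\nabla^{c*}$ and $\nabla^c$. These are controlled by \eqref{eq:laplace}.
\end{proof}

For $\Theta=\omega$ and $\kappa=0$, this is the inequality of Donnelly--Fefferman and Gromov \cite{DF83,Gro91}, namely $\|u\|\leq Ca\|\Dir u\|$ in degrees $\neq n$. Applied to forms of degree $n-1$ orthogonal to $\ker\nabla$, it also shows that the range of $\nabla$ in degree $n$ is closed. We obtain:

\begin{lemma}\label{lem:DF}
Assume that $\omega=d\eta$ with $|\eta|\leq a$, and that $\varphi$ is pluriharmonic. Let $u$ be a closed $L^2$ form, orthogonal to the harmonic forms if it has degree $n$. Then $u=\nabla w$ with $\|w\|\leq Ca\|u\|$, where $C$ depends only on $n$.\qed
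\end{lemma}

\section{Variation of the K\"ahler metric}\label{sec:variation}

\subsection{}\label{subsec:family}
Let $(E,\nabla,h)$ be a harmonic bundle on a K\"ahler manifold $(M,\omega_\infty)$, which need not be complete. Let $\Theta=d\eta$ be a semipositive $(1,1)$-form and let $\varphi$ be a real function. Put
\[
\omega_j=\omega_\infty+j^{-4}\Theta\qquad(j=1,2,\dots).
\]
We assume that \emph{$\omega_1$ is complete, $|\eta|_{\omega_1}\leq\kappa$ and $|dd^c\varphi|_{\omega_\infty}\leq\kappa$}. In this section, the constants $C$ depend only on $n$ and $\kappa$.

For $j\leq\infty$, let $\|\cdot\|_j$ be the $L^2$ norm for $\omega_j$ and $e^{-\varphi}h$, and let $C_j$ be the complex of forms $u$ such that $u$ and $\nabla u$ are $L^2$. For finite $j$, the $C_j$ are the same complex, with equivalent norms. Norms of operators always refer to the $L^2$ norms. We write $\{\nabla,H\}=\nabla H+H\nabla$.

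\begin{lemma}\label{lem:step}
If $|i-j|=1$ and $u$ is in the domain of $\Dir_j$, then
\[
\|u\|_i^2\leq(1+Cj^{-2})\|u\|_j^2+Cj^{-3}\|u\|_j\|\Dir_ju\|_j.
\]
\end{lemma}

\begin{proof}
We have $\omega_i=\omega_j+\delta\Theta$, with $|\delta|\leq Cj^{-5}$. At a given point, diagonalize $\Theta$ with respect to $\omega_j$. Its eigenvalues $\lambda_a$ lie in $[0,j^4]$. Passing from $\omega_j$ to $\omega_i$ multiplies the density $|u|^2dV$ of a basic form by $\prod_a(1+\delta\lambda_a)^{1-\nu_a}$, where $\nu_a\in\{0,1,2\}$ is the number of its factors among $dz_a,d\ov z_a$. On this form, $[\Theta\wedge{},\Lambda_j]$ is the multiplication by $\sum_a(\nu_a-1)\lambda_a$. Hence
\[
\|u\|_i^2=\|u\|_j^2-\delta\langle[\Theta\wedge{},\Lambda_j]u,u\rangle_j+O(j^{-2})\|u\|_j^2.
\]
As $\omega_j\geq j^{-4}\omega_1$, we have $|\eta|_{\omega_j}\leq\kappa j^2$. We conclude with lemma \ref{lem:basic}.
\end{proof}

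\subsection{}
Put $\Pi_j=(1+j^{-4}\Delta_j)^{-1}$ and $K_j=j^{-4}\nabla_j^*\Pi_j$. Then $\Pi_j$ commutes with $\nabla$, and
\begin{equation}\label{eq:homotopy}
1-\Pi_j=\{\nabla,K_j\},\qquad\|K_j\|_j\leq j^{-2}.
\end{equation}
Define
\[
P_j=\Pi_2\Pi_3\cdots\Pi_j:C_j\longrightarrow C_1,\qquad Q_j=\Pi_{j-1}\cdots\Pi_2\Pi_1:C_1\longrightarrow C_j.
\]

\begin{lemma}\label{lem:transfer}
\begin{enumerate}
\item
For $i\leq j$, the products $\Pi_{i+1}\cdots\Pi_j:C_j\to C_i$ and $\Pi_{j-1}\cdots\Pi_i:C_i\to C_j$ have norm at most $C$.
\item
Let $(C'_j)$ be a second family as in \S\ref{subsec:family}, on an open subset of $M$. Assume that the restriction $R:C_j\to C'_j$ has norm at most $a$ for all finite $j$. Then each of the morphisms
\[
R-Q'_jRP_j:C_j\to C'_j,\qquad R-P'_jRQ_j:C_1\to C'_1,\qquad Q'_jR-RQ_j:C_1\to C'_j
\]
is of the form $\{\nabla,H_j\}$, with $\|H_j\|\leq Ca$.
\end{enumerate}
\end{lemma}

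\begin{proof}
If $v=\Pi_ju$, then $\|u\|_j^2\geq\|v\|_j^2+2j^{-4}\|\Dir_jv\|_j^2$. On the other hand,
\[
Cj^{-3}\|v\|_j\|\Dir_jv\|_j\leq j^{-4}\|\Dir_jv\|_j^2+C^2j^{-2}\|v\|_j^2.
\]
Lemma \ref{lem:step} thus gives $\|\Pi_ju\|^2_{j\pm1}\leq(1+Cj^{-2})\|u\|_j^2$. The infinite product of these factors converges, which proves (1).

For (2), write the telescoping sum
\[
R-Q'_jRP_j=\sum_{i=1}^{j-1}(\Pi'_{j-1}\cdots\Pi'_{i+1})\,(R-\Pi'_iR\,\Pi_{i+1})\,(\Pi_{i+2}\cdots\Pi_j).
\]
By \eqref{eq:homotopy}, the middle factor is $\{\nabla,K'_iR+\Pi'_iRK_{i+1}\}$, and this homotopy has norm at most $Cai^{-2}$. The outer factors are bounded by (1). The two other morphisms telescope in the same way, with middle factors $R-\Pi'_{i+1}R\,\Pi_i$ and $\Pi'_iR-R\,\Pi_i$.
\end{proof}

\subsection{}
Fix a free ultrafilter on the integers. By a \emph{weak limit} we mean the limit along this ultrafilter for the weak topology of $L^2_{\mathrm{loc}}(M)$. A sequence with $\|u_j\|_j\leq a$ has a weak limit $u$, and $\|u\|_\infty\leq a$. In particular, the weak limit of the $Q_j$ is a bounded morphism $Q:C_1\to C_\infty$.

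\begin{lemma}\label{lem:limit}
Assume that test forms are dense in $C_\infty$ for the graph norm.
\begin{enumerate}
\item
The map $Q:H^\bullet(C_1)\to H^\bullet(C_\infty)$ commutes with restrictions $R$ as in lemma \ref{lem:transfer}. If $u$ is closed and $\sup_j\|u\|_j<\infty$, it sends the class of $u$ to the class of $u$.
\item
It is surjective.
\item
It is bijective if $\omega_\infty$ is complete.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion is the weak limit of the third homotopy in lemma \ref{lem:transfer}(2). For the second, take the weak limit in
\[
u-Q_ju=\nabla\sum_{i<j}\Pi_{j-1}\cdots\Pi_{i+1}K_iu.
\]

(2) Let $u$ be a test form. We have $\|(1-\Pi_j)u\|_j\leq j^{-2}\|\Dir_ju\|_j$, and $\|\Dir_ju\|_j$ is bounded. So $P_ju$ converges in norm to some $Pu$, with $\|Pu\|_1\leq C\|u\|_\infty$ and $\nabla Pu=P\nabla u$. By density, $P$ extends to a morphism $C_\infty\to C_1$. The weak limit of $u=Q_jP_ju+\{\nabla,H_j\}u$ is an identity $u=QPu+\{\nabla,H\}u$, with $\|H\|_\infty\leq C$. By density again, it holds on $C_\infty$.

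(3) Let $u\in C_1$ be closed. By lemma \ref{lem:transfer}(2), it is cohomologous to the weak limit of $P_jQ_ju$. So it suffices to show that this limit is $PQu$.

Given $\eps>0$, choose a cut-off function $\chi$ with compact support, such that $|d\chi|_{\omega_\infty}\leq\eps$ and $\|(1-\chi)u\|_1\leq\eps$. With $c_j=[\Dir_j,\chi]$ we have
\[
[\Pi_j,\chi]=-j^{-4}\Pi_j(\Dir_jc_j+c_j\Dir_j)\Pi_j,
\]
and this has norm at most $C\eps j^{-2}$. Hence $\|[Q_j,\chi]\|\leq C\eps$. It follows that $(1-\chi)Q_ju$ and $(1-\chi)Qu$ have norms $O(\eps)$, uniformly in $j$.

It remains to treat the forms $v_j=\chi Q_ju$, with weak limit $v=\chi Qu$. They are supported in a fixed compact set and have bounded graph norms. For $i<j$,
\[
P_iv_j-P_jv_j=\sum_{l=i+1}^jP_{l-1}\{\nabla,K_l\}v_j,
\]
so the value of this current on a given test form is $O(1/i)$, uniformly in $j$. For fixed $i$, the weak limit of $P_iv_j$ is $P_iv$. Finally $P_iv\to Pv$, because $v$ is an $L^2$ form with compact support. Thus the weak limit of $P_jv_j$ is $Pv$.
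\end{proof}

\section{Proof of theorem \ref{th:stokes} (first part)}\label{sec:weights}

We prove here a Poincar\'e lemma on $\wt Y$ for forms which decay like a small power of $f$. As in \cite{Sab99}, we integrate in directions along which the exponential factor is monotonic. Because of the extra decay, logarithmic factors play no role.

Denote by $\|\cdot\|_{(b)}$ the $L^2$ norm for $\omega_{\log}$ and $|f|^{-2b}h$. Let $\cL^+$ (resp.\ $\cL^\infty$) be the complex of forms $u$ such that $\|u\|_{(b)}+\|\nabla u\|_{(b)}$ is locally finite for some $b>0$ (resp.\ for every $b$). Like $\cA$, these are complexes of fine sheaves on $\wt Y$. We keep the same names for their direct images on $X$.

We also need a version with a parameter. For it, let $S=\{z=0\}\subset f^{-1}(0)$ in coordinates $(s,z)$, and let $y\in S$. Assume that the ideal of $S$ becomes invertible on $Y$, and that $s$ is a submersion on each $D_J$ above $y$. Let $(\rho_\nu)$ be any family of numbers in $]0,1]$. Consider families of forms $u_\nu$ defined on $V\cap\{|z|<c\rho_\nu\}$, where the open set $V\subset\wt Y$ and the constant $c>0$ do not depend on $\nu$ and may be shrunk. The norms of $u_\nu$ are computed with
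\begin{equation}\label{eq:adiabatic}
\omega_{\log}+\rho_\nu^{-2}dd^c|s|^2
\end{equation}
in place of $\omega_{\log}$. We call the family \emph{bounded} (resp.\ \emph{negligible}) if
\[
\sup_\nu\bigl(\|u_\nu\|_{(b)}+\|\nabla u_\nu\|_{(b)}\bigr)<\infty
\]
for some $b>0$ (resp.\ for every $b$).

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item
The inclusion $\cA\to\cL^+$ is a quasi-isomorphism.
\item
Near the fibre of $\wt Y$ over $y$, a bounded family with negligible differential is the sum of a negligible family and of the differential of a bounded family.
\end{enumerate}
\end{lemma}

\begin{proof}
Germs of bounded families modulo negligible ones form a bounded complex of fine sheaves on the compact fibre. So both assertions are local near a point $x\in\partial\wt Y$. By (W2), we may replace $h$ with $h_0$. We are thus reduced to scalar forms, with $\nabla=d$ and with the weight $e^{2\reel\ga}$.

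Choose coordinates centred at the image of $x$ such that $\ga=w^{-\mu}$, or $\ga=0$, in which case we put $\mu=0$. In case (2), we take the components of $s$ among $w_{\ell+1},\dots,w_n$. We may assume that $\omega_{\log}$ is the Euclidean metric in the variables $\zeta=(\log w_1,\dots,\log w_\ell,w_{\ell+1},\dots,w_n)$.

Let $F_\tau$ be a flow of translations in one of the variables $\log w_i$, with generator $\xi$. It is isometric for $\omega_{\log}$ and for all the metrics \eqref{eq:adiabatic}, and the length of $\xi$ does not depend on $\nu$. We have
\begin{equation}\label{eq:cartan}
1=\{d,K\}+F_{\tau_0}^*,\qquad K=-\int_0^{\tau_0}F_\tau^*\iota_\xi\,d\tau.
\end{equation}

\subsubsection*{First case: $\mu_i=0$ for some $i\leq\ell$}
Take the flow $w_i\mapsto e^{-\tau}w_i$. It preserves $\ga$, and $|f\circ F_\tau|\lesssim e^{-\tau}|f|$. So $F_\tau^*$ has norm $O(e^{-b\tau})$ for $\|\cdot\|_{(b)}$, if $b>0$. We can let $\tau_0\to\infty$, and we get $1=\{d,K\}$ with $K$ bounded for each $b>0$.

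\subsubsection*{Second case: $\mu_i>0$ for all $i\leq\ell$}
Then $|\ga|\gtrsim|f|^{-\delta}$ for some $\delta>0$. Take the flow $w_1\mapsto e^{\lambda\tau}w_1$, where $\lambda\in\CC$ is such that $-\lambda\ga/|\ga|=1$ at $x$. If $\tau_0$ is small we have, near $x$,
\[
\reel\ga\circ F_\tau-\reel\ga\gtrsim\tau|\ga|\qquad(0\leq\tau\leq\tau_0).
\]
So $K$ is bounded for each $b$, and $\|F_{\tau_0}^*u\|_{(b')}\lesssim\|u\|_{(b)}$ for all $b$ and $b'$, the left-hand side being computed on a smaller neighbourhood.

\medskip
In case (2), $|z|$ is comparable to the absolute value of a monomial in $w_1,\dots,w_\ell$. Hence $|z|\circ F_\tau\lesssim|z|$ for both flows, and our operators act on families, after $c$ is decreased. Formula \eqref{eq:cartan} now proves (2). It also shows that $\cL^\infty\to\cL^+$ is a quasi-isomorphism.

To compare $\cA$ with $\cL^\infty$, we use de~Rham's regularization. For $q$ large and $a\in\CC^n$ with $|a|\leq1$, the maps $\zeta\mapsto\zeta+|w_1\cdots w_\ell|^qa$ are $C^1$-close to the identity near $x$, have bounded derivatives, and change $\ga$ by a bounded amount. Average the pull-backs by these maps against a smooth probability density in $a$. The resulting operator has a smooth kernel whose derivatives have moderate growth, so it sends $\cL^\infty$ into $\cA$. The homotopy to the identity obtained by scaling $a$ preserves both complexes. This proves (1).
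\end{proof}

\section{Proof of theorem \ref{th:stokes} (continued)}\label{sec:stokes}

\subsection{}
Let $\Xi$ be the set of points having no neighbourhood on which $\omega_X$ has the Stokes property for both $E$ and $E^\vee$. Suppose that $\Xi\neq\emptyset$, and choose $S$ as in \S\ref{subsec:generic}. After blowing up $Y$ further, the ideal of $S$ is invertible on $Y$. We construct $\omega_\psi$ on this $Y$. By lemma \ref{lem:coord}, $s$ is a submersion on all the $D_J$ above a small ball $X_0=\{|x|<r\}$ centred at a generic point $y$.

We use \S\ref{sec:variation} with
\[
M=U\cap X_0,\qquad\omega_\infty=-dd^c\log(r^2-|x|^2),\qquad\Theta=\omega_\psi,
\]
and with the metrics $|f|^{-2b}h$, for $0\leq b\leq1$. As $\log|f|$ is pluriharmonic on $M$, \emph{the constants do not depend on $b$}.

Let $C_\infty$ be the limit complex for $b=0$, and let $C_{\min}\subset C_\infty$ be the closure of the test forms for the graph norm. Since $\omega_\infty$ is complete along $\partial X_0$, membership in $C_{\min}$ is a local condition on $X_0$. It holds automatically away from $S$. We will show that $C_{\min}=C_\infty$. The same argument applies to $E^\vee$, and this contradicts $y\in\Xi$.

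\begin{lemma}\label{lem:tube}
Let $b>0$, and let $(u_j)$ be a sequence of $k$-forms whose graph norms for $\omega_j$ and $|f|^{-2b}h$ are bounded. Then its weak limit $u$ belongs to $C_{\min}$.
\end{lemma}

\begin{proof}
Centre the coordinates at any point of $S\cap X_0$, and fix a small $\eps>0$. For $0<\rho\leq\eps$, consider the tube $\Omega=\{|s|<\eps,\ |z|<\rho\}$ and put
\[
\delta=\Bigl(1-\frac{|s|^2}{\eps^2}\Bigr)\Bigl(1-\frac{|z|^2}{\rho^2}\Bigr),\qquad g_i=\rho^{-2}\omega_X-dd^c\log\delta+i^{-4}\omega_\psi.
\]
Let $T_i$ be the $L^2$ complex on $\Omega\cap U$ for $g_i$ and $\rho^{2(n-k)}\delta^{2n}|f|^{-2b}h$. This family satisfies the assumptions of \S\ref{subsec:family}, with $\kappa$ independent of $\rho$. All constants below are independent of $\rho$ and $j$.

For $j^{-2}\leq\rho$, choose $i$ such that $i^{-4}\asymp\rho^{-2}j^{-4}$. Then $\rho^{-2}\omega_j\lesssim g_i\lesssim\delta^{-2}\rho^{-2}\omega_j$. The norm of a $q$-form for $\rho^{-2}\omega_j$ and $\rho^{2(n-k)}h$ is $\rho^{q-k}$ times its norm for $\omega_j$ and $h$. Hence $u_j$ and $\rho^{-1}\nabla u_j$ are bounded in $T_i$. By lemma \ref{lem:transfer}(1), the forms $v=P_iu_j$ and $\rho^{-1}\nabla v$ are bounded in $T_1$.

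As the ideal of $S$ is invertible on $Y$, we have $dd^c|z|^2\lesssim|z|^2\omega_{\log}$. By \eqref{eq:model}, on the tube of half size, $g_1$ and \eqref{eq:adiabatic} therefore differ at most by a factor $Ct^4$. This factor is absorbed by decreasing $b$. So $v$ and $\rho^{-1}\nabla v$, indexed by $\nu=(\rho,j)$, are bounded families in the sense of \S\ref{sec:weights}. Apply lemma \ref{lem:weights}(2) first to $\rho^{-1}\nabla v$, which gives a bounded family $v'$, and then to $v-\rho v'$. We get
\[
v=\nabla w+\rho v'+v'',
\]
with $w,v'$ bounded and $v''$ negligible. This holds on a tube $\Omega'=\{|s|<\eps',\ |z|<c\rho\}$, where $\eps'\leq\eps/2$ and $c\leq1/2$ are fixed.

Define $T'_i$ on $\Omega'$ in the same way as $T_i$ on $\Omega$, but without the factor $|f|^{-2b}$. On the tubes we have $|f|\lesssim\rho$. So there is $\beta>0$ such that the restriction $R:T_i\to T'_i$ has norm $O(\rho^\beta)$ for all $i$, and such that, in $T'_1$,
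\[
\|w\|\lesssim\rho^\beta,\qquad\|\rho v'+v''\|\lesssim\rho^{1+\beta}.
\]
Lemma \ref{lem:transfer}(2) gives, with $\|H_i\|\lesssim\rho^\beta$,
\[
Ru_j=\nabla(Q'_iw+H_iu_j)+Q'_i(\rho v'+v'')+H_i\nabla u_j.
\]
In $T'_i$, the $(k-1)$-form $Q'_iw+H_iu_j$ has norm $O(\rho^\beta)$, and the last two terms have norm $O(\rho^{1+\beta})$. Now return to the norms defined by $\omega_j$ and $h$, and take weak limits in $j$. We obtain a form $w_\rho$ on $\{|s|<\eps'/2,\ |z|<c\rho/2\}$ such that, for $\omega_X$ and $h$,
\begin{equation}\label{eq:gain}
\|w_\rho\|+\|u-\nabla w_\rho\|\lesssim\rho^{1+\beta}.
\end{equation}

Let $\chi(z)$ be a cut-off function equal to $1$ near $0$, supported in $\{|z|<c\rho/2\}$, with $|d\chi|\lesssim1/\rho$. Put $u_\rho=(1-\chi)u-d\chi\wedge w_\rho$. Then
\[
\nabla u_\rho=(1-\chi)\nabla u-d\chi\wedge(u-\nabla w_\rho).
\]
By \eqref{eq:gain}, $u_\rho$ tends to $u$ for the graph norm on $\{|s|<\eps'/2\}$, as $\rho\to0$. Since $u_\rho$ vanishes near $S$, it belongs locally to $C_{\min}$, and so does $u$.
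\end{proof}

\subsection{}
We now remove the weight. Let $\gamma$ be a test form. Let $u_j^b$ minimize
\[
\|u\|^2+\|\nabla u-\gamma\|^2,
\]
the norms being computed with $\omega_j$ and $|f|^{-2b}h$, and let $\mu_j^b$ be the minimum. The form $v_j^b=\gamma-\nabla u_j^b$ satisfies $\nabla^*v_j^b=u_j^b$ and $\nabla v_j^b=\nabla\gamma$, and we have $\nabla^*u_j^b=0$. So $u_j^b$, $v_j^b$ and their images by $\Dir_j$ are bounded, uniformly in $j$ and $b$. Using each minimizer as a competitor for the neighbouring indices, we deduce from lemma \ref{lem:step} that
\[
|\mu_{j+1}^b-\mu_j^b|\leq C_\gamma j^{-2}.
\]
For fixed $j$, the metric $\omega_j$ is complete, so test forms are dense and $\mu_j^b$ decreases to $\mu_j^0$ as $b\to0$. The last inequality shows that this convergence is \emph{uniform in $j$}.

By Pythagoras' theorem, and since $|f|<1$, we have for $\omega_j$ and $h$
\[
\|u_j^b-u_j^0\|^2+\|\nabla(u_j^b-u_j^0)\|^2\leq\mu_j^b-\mu_j^0.
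\]
Hence the weak limits $u^b$ of the $u_j^b$ tend to $u^0$ for the graph norm. By lemma \ref{lem:tube}, $u^0\in C_{\min}$.

Similarly, $v_j^0-\gamma$ minimizes $\|v\|^2+\|\nabla^*v+\nabla^*\gamma\|^2$. The Hodge operator turns this into the preceding problem for $E^\vee$, with a test form which depends on $j$. This dependence is harmless: these test forms converge uniformly with fixed support, and the minimizer is a contracting linear function of the datum. We conclude that $v^0=\gamma-\nabla u^0$ is a limit of test forms for the graph norm of $\nabla^*$. Moreover $\nabla^*v^0=u^0$.

Let $x\in C_\infty$ be orthogonal to $C_{\min}$ for the graph scalar product. Then
\[
\langle\nabla x,\gamma\rangle=\langle\nabla x,\nabla u^0\rangle+\langle\nabla x,v^0\rangle=\langle\nabla x,\nabla u^0\rangle+\langle x,u^0\rangle=0.
\]
As $\gamma$ is arbitrary, $\nabla x=0$. Then $x$ is orthogonal in $L^2$ to all test forms, so $x=0$.\hfill\qed

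\section{Proof of theorem \ref{th:poincare} (first part)}\label{sec:constant}

We may assume that $\omega=d\eta$, with $\eta$ bounded. Both $\omega$ and $\omega^o$ have the Stokes property for $E$ and $E^\vee$, by theorem \ref{th:stokes} or by completeness. Let now $\Xi$ be the set of points having no neighbourhood on which \eqref{eq:star} holds for all four $L^2$ complexes, and suppose that $\Xi\neq\emptyset$.

Choose $S$ as in \S\ref{subsec:generic}. Choose a Whitney stratification adapted to $S$ and to the complexes $\cA$, $\cB$, $\DR(\cM_{\min})$ of $E$ and of $E^\vee$. Choose a generic point $y$, near which $S$ is a stratum, and coordinates as in lemma \ref{lem:coord}. In this section we prove:

\begin{lemma}\label{lem:constant}
If $\cL$ is any of the four complexes, the cohomology sheaves of $\cL_{|S}$ are locally constant near $y$.
\end{lemma}

We may assume that $m\geq1$. We write the proof for $E$ and $\omega$, the other cases being identical. The flow of a vector field tangent to $S$ does not act boundedly on $(E,h)$ in general. We use instead an estimate for the Higgs operator, in which each exponential factor has its own vector field.

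\subsection{}
Let $\Omega=\Omega_1\times\dots\times\Omega_m\times\prod_k\{|z_k|<r'_k\}$. Here $r_k<r'_k<2r_k$, and the $\Omega_i\subset\CC$ are open rectangles whose product is relatively compact in $\{|s|<r_0\}$. Let $\delta_{i1},\dots,\delta_{i4}$ be the distances from $s_i$ to the sides of $\Omega_i$, and put $\phi_i=-\sum_a\log\delta_{ia}$. Let $\phi'_k$ be a smooth convex nondecreasing function of $|z_k|^2$, which vanishes for $|z_k|\leq r_k/2$ and is equal to $-\log(r_k'^2-|z_k|^2)$, up to a constant, for $|z_k|\geq r_k$. Put
\[
\phi=\sum_i\phi_i+\sum_k\phi'_k,\qquad\wt\phi_1=\phi_1+2\log\delta_{11},\qquad\varphi=\tau\wt\phi_1+2n(\phi-\phi_1),
\]
where $\tau>0$. The weight $e^{-\varphi}$ blows up along the face $\{\delta_{11}=0\}$ and decays along the other faces of $\Omega$.

\begin{lemma}\label{lem:acyclic}
For $\tau$ large, the $L^2$ complex on $\Omega\cap U$ defined by $\omega+dd^c\phi$ and $e^{-\varphi}h$ is acyclic.
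\end{lemma}

\begin{proof}
Put $g=\omega_\psi+dd^c\phi$. This is a complete K\"ahler metric. Apply lemma \ref{lem:limit}(3) with $\omega_\infty=g$ and $\Theta=\omega$, and lemma \ref{lem:limit}(2) with $\omega_\infty=\omega+dd^c\phi$ and $\Theta=\omega_\psi$. In the second case, test forms are dense by the Stokes property and by completeness along $\partial\Omega$. The two families have the same complex $C_1$. So it is enough to prove the lemma for the metric $g$.

Consider a point of $Y$ above $\ov\Omega$. Let $k$ be the largest index such that $|z_k|\geq r_k/2$ at this point, or $k=0$ if there is none. By lemma \ref{lem:coord}, the functions $s,z_1,\dots,z_k$ can be taken among the coordinates $w_{\ell+1},\dots,w_n$. For each $\ga$ in (W3), absorb the unit of $\ga$ in one of $w_1,\dots,w_\ell$, and let $\xi_\ga$ be the vector field $\partial/\partial s_1$ in the resulting coordinates. It is holomorphic and logarithmic, and $\xi_\ga s_1=1$. Near our point, it kills $\ga$, the functions $s_2,\dots,s_m$, and every $z_i$ such that $|z_i|\geq r_i/2$.

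Cover the compact set $\pi^{-1}(\ov\Omega)$ by finitely many such charts, with a partition of unity $(\chi_\alpha)$. In each chart, let $K_\alpha$ be the mean of $\sum_\ga\varpi_\ga\iota_{\xi_\ga}$ over the Galois group of the ramification. Put
\[
\lambda=\sum_a\delta_{1a}^{-1},\qquad\vartheta=(\partial\wt\phi_1/\partial s_1)^{-1},\qquad K=\vartheta\sum_\alpha\chi_\alpha K_\alpha.
\]
Because of the change of sign in front of $\log\delta_{11}$, the function $\wt\phi_1$ has no critical point, and $|\vartheta|\asymp\lambda^{-1}$. It follows that $\partial\vartheta/\partial\ov s_1$ is bounded, so that $|\ov\partial\vartheta|_g\lesssim\lambda^{-1}$. We also have $|\xi_\ga|_g\lesssim\lambda$. In particular $K$ is bounded.

The operators $K_\alpha$ anticommute with $\ov\partial_E$ and with $\ov\partial\varphi\wedge{}$. Thus \eqref{eq:higgs} gives
\[
\{\nabla'',K\}=\frac\tau2+\vartheta\sum_\alpha\chi_\alpha\{\theta,K_\alpha\}+\ov\partial\vartheta\wedge\sum_\alpha\chi_\alpha K_\alpha+\vartheta\sum_\alpha\ov\partial\chi_\alpha\wedge K_\alpha.
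\]
The last three terms do not depend on $\tau$, and we claim that they are bounded. For the first one, $\{\theta,K_\alpha\}$ is the mean of $\sum\varpi_\ga\theta_\ga(\xi_\ga)$, since $\xi_\ga\ga=0$, and we use (W3). The second one is bounded by the estimates above.

In the third one, since $\sum\ov\partial\chi_\alpha=0$, we may locally replace $K_\alpha$ with $K_\alpha-K_{\alpha'}$ for a fixed $\alpha'$. This difference is a combination of terms $\varpi_\ga\varpi_{\ga'}\iota_{\xi_\ga-\xi_{\ga'}}$. The logarithmic vector field $\xi_\ga-\xi_{\ga'}$ has length zero for $dd^c\phi$. By \eqref{eq:model}, its length for $g$ is $O((t\log^2t)^{-1/2})$, while $|\ov\partial\chi_\alpha|_g=O((t\log^2t)^{1/2})$. The claim follows.

For a test form $u$ we therefore have, with $C$ independent of $\tau$,
\[
(\tau/2-C)\|u\|^2\leq|\langle Ku,\nabla''^*u\rangle|+|\langle K\nabla''u,u\rangle|\leq C\|u\|\bigl(\|\nabla''u\|+\|\nabla''^*u\|\bigr).
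\]
As $|dd^c\varphi|_g=O(\tau)$, formula \eqref{eq:laplace} gives $\Delta\geq C^{-1}\tau^2-C\tau$ for $\tau$ large. The metric $g$ being complete, the Laplacian is then invertible.
\end{proof}

\subsection{}
We can now prove lemma \ref{lem:constant}. Let $W=\prod_k\{|z_k|\leq r_k\}$. Let $I\subset\{|s|<r_0\}$ be a product of $2m$ closed intervals, possibly reduced to points. Let $I_0$ be a face of $I$, obtained by replacing one interval with one of its ends. We claim that the restriction
\begin{equation}\label{eq:face}
H^\bullet(I\times W,\cL)\longrightarrow H^\bullet(I_0\times W,\cL)
\end{equation}
is bijective. By symmetry, we may assume that $I_0$ is the set where $\reel s_1$ is minimal, and that $I_0\neq I$.

A relative class is represented by a closed form $u$ defined near $I\times W$ and vanishing near $I_0\times W$. Choose $\Omega$ by enlarging $I\times W$ slightly, except that the face $\{\delta_{11}=0\}$, which is parallel to $I_0\times W$, is moved slightly inwards. Take $\tau\geq2n+2$ large. Then $u$ belongs to the complex of lemma \ref{lem:acyclic}, so $u=\nabla w$ in this complex. Near the interior of the face $\{\delta_{11}=0\}$, the form $w/\delta_{11}$ is $L^2$ for $\omega$ and $h$. The extension of $w$ by zero across this face is thus a primitive of $u$ near $I\times W$, and it vanishes near $I_0\times W$. This proves the claim.

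By iterating \eqref{eq:face}, restriction from a box to any of its vertices is bijective. Using a smaller box having a given point of $I$ as a vertex and sharing a vertex with $I$, we see that the same holds for restriction to any point of $I$. Hence the direct image by $s$ of $\cL_{|\{z\in W\}}$ has locally constant cohomology.

Let $\cL_!$ be the extension by zero of $\cL_{|X-S}$. As \eqref{eq:star} holds on $X-S$ near $y$, the complex $\cL_!$ is constructible for our stratification. By lemma \ref{lem:coord}, the map $s$ is a proper stratified submersion on $X\cap\{z\in W\}$, faces included. By Thom's isotopy lemma, the direct image of $\cL_{!|\{z\in W\}}$ has locally constant cohomology too. The cone of the morphism between the two direct images is $\cL_{|S}$.\hfill\qed

\section{Proof of theorem \ref{th:poincare} (continued)}\label{sec:end}

\subsection{}\label{subsec:duality}
Put $c=n-m$, and let $i:S\hookrightarrow X$ be the inclusion. By lemma \ref{lem:constant}, the cohomology sheaves of our four complexes are locally constant on the strata near $y$, possibly of infinite rank on $S$. Consider the following conditions on such a complex $\cL$:
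\begin{enumerate}[(a)]
\item
the spaces $\cH^k(\cL)_y$ are finite dimensional;
\item
$\cH^k(\cA)_y\to\cH^k(\cL)_y$ is surjective for $k\geq c$;
\item
$\cH^k(i^!\cL)_y\to\cH^k(i^!\cB)_y$ is injective for $k\leq c$.
\end{enumerate}
Together they imply \eqref{eq:star} near $y$. Indeed, \eqref{eq:star} holds off $S$, and $\cA$ and $\cB$ are perverse. So (b) and (c) give the support and cosupport conditions for $\cL$ along $S$, and they show that the cokernel of $\cA\to\cL$ and the kernel of $\cL\to\cB$ vanish.

\emph{If \textup{(a)} holds for $E$, then \textup{(b)} for $E$ is equivalent to \textup{(c)} for $E^\vee$}, the metric on $U$ being the same. To see this, let $\Omega$ be a small ball centred at $y$. For any of our complexes $\cF$, we have by \cite[lemma 8.4.7]{KS90}
\[
H^k(\Omega,\cF)=\cH^k(\cF)_y,\qquad H^{2n-k}_c(\Omega,\cF)=\cH^{2c-k}(i^!\cF)_y.
\]
The operator $\nabla$ is closed on the Fr\'echet space of forms which are locally $L^2$ on $\Omega$, and it has closed range by (a). The dual space consists of the $E^\vee$-valued $L^2$ forms with compact support in $\Omega$. By the Stokes property, the transpose of $\nabla$ is $\pm\nabla$ on its maximal domain. The Hahn--Banach theorem now shows that $\int u\wedge v$ is a perfect pairing between $H^k(\Omega,\cL(E))$ and $H_c^{2n-k}(\Omega,\cL(E^\vee))$. The same holds for the Fr\'echet complex $\Gamma(\Omega,\cA(E))$, whose dual is $\Gamma_c(\Omega,\cB(E^\vee))$. The maps in (b) and (c) are thus transposes of each other.

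\subsection{}\label{subsec:modelcase}
We first treat the metric $\omega^o$. The idea of solving $\nabla w=u$ with an auxiliary weight, uniformly as the weight disappears, and of extending the solution by zero, is used in \cite{SZ21} in the tame case.

Fix a small $a>0$. Let $T=\{z=0,\ |s_1|=\dots=|s_m|=a\}$, and put
\[
\Phi=|z|^2+\sum_{l=1}^m\log^2|s_l/a|+\psi.
\]
Near $T$, the function $\Phi$ is continuous and nonnegative, and it vanishes exactly on $T$. So the sets $\Omega_\eps=\{\Phi<\eps\}$ form a basis of neighbourhoods of $T$. Near $T$, the metric $dd^c\Phi$ is quasi-isometric to $\omega^o$, and we use it in place of $\omega^o$. The form $d\Phi$ is bounded for it.

\begin{lemma}\label{lem:artin}
Let $\eps$ be a small regular value of $\Phi_{|U}$, and let $\cL=\cL^\bullet_{(2)}(E,\omega^o)$.
\begin{enumerate}
\item
A closed section of $\cL$ of degree $>n$, defined near $\ov\Omega_\eps$, is exact on $\Omega_\eps$.
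\item
If $u\in\Gamma_c(\Omega_\eps,\cL)$ has degree $\leq n$ and is exact in $\Gamma_c(\Omega_\eps,\cB)$, then it is exact in $\Gamma_c(\Omega_{2\eps},\cL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta=\eps-\Phi$ and
\[
g=-dd^c\log\delta=\delta^{-1}dd^c\Phi+\delta^{-2}d\Phi\wedge d^c\Phi.
\]
This metric is complete on $\Omega_\eps\cap U$ and has a bounded primitive. Its eigenvalues with respect to $dd^c\Phi$ are $\delta^{-1}$, taken $n-1$ times, and a number $\lambda$ with $\delta^{-1}\leq\lambda\lesssim\delta^{-2}$. Consider a basic $q$-form having $\nu\in\{0,1,2\}$ factors among $\partial\Phi,\ov\partial\Phi$. Passing to $g$ multiplies its density $|u|^2dV$ by
\begin{equation}\label{eq:factor}
\delta^{q-\nu-n+1}\lambda^{1-\nu}.
\end{equation}
This factor is bounded from above if $q>n$. So (1) follows from lemma \ref{lem:DF}.

For (2), equip $E$ with the pluriharmonic metric $|f|^{2b}h$, where $b>0$. We claim that, if $u$ has degree $n$, it is orthogonal to the harmonic forms. Indeed, the Hodge operator turns a harmonic form into a closed $E^\vee$-valued form $v$ which is $L^2$ for $g$ and $|f|^{-2b}h^\vee$. By \eqref{eq:model}, $v$ is a section of $\cL^+(E^\vee)$ on $\Omega_\eps$. Lemma \ref{lem:weights}(1) gives $v=v_0+\nabla v_1$, with $v_0$ a closed section of $\cA(E^\vee)$ and $v_1$ a section of $\cL^+(E^\vee)$. Now $\int u\wedge v_0=0$ because $u$ is exact in $\Gamma_c(\Omega_\eps,\cB)$, and $\int u\wedge\nabla v_1=0$ by the Stokes property. This proves the claim.

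Lemma \ref{lem:DF} thus provides a primitive of $u$ whose norm for $g$ and $|f|^{2b}h$ is bounded independently of $b$. Letting $b\to0$, we get a primitive $w$ which is $L^2$ for $g$ and $h$. It has degree $q<n$. In these degrees, \eqref{eq:factor} is bounded from below, and it is at least $\delta^{-1}$ if $\nu\leq1$. Hence $w$ and $\delta^{-1/2}d\Phi\wedge w$ are $L^2$ for $\omega^o$.

Let $\chi_r$ be a function of $\delta$ which rises from $0$ to $1$ on $[r,2r]$, with derivative $O(1/r)$. Since $\eps$ is a regular value, the layer $\{r\leq\delta\leq2r\}$ has volume $O(r)$ in any compact subset of $U$. By the Cauchy--Schwarz inequality, $d\chi_r\wedge w$ tends to $0$ in $L^1_{\mathrm{loc}}(U)$ as $r\to0$. So the extension of $w$ by zero is a section of $\cL$ with differential $u$.
\end{proof}

For any of our complexes $\cF$, both $i^{-1}\cF$ and $i^!\cF$ are constant on a ball of $S$ containing the real $m$-torus $T$. By the K\"unneth formula, $\cH^{k-m}(\cF)_y$ is a functorial direct summand of $H^k(T,\cF)$, and $\cH^{k-m}(i^!\cF)_y$ is one of $H^k_T(X,\cF)$.

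Lemma \ref{lem:artin}(1) gives $H^k(T,\cL)=0$ for $k>n$. Hence $\cH^k(\cL)_y=0$ for $k>c$.

By \cite[lemma 8.4.7]{KS90}, applied to $\Phi-\psi$, the map $H^k_T(X,\cL)\to H^k_c(\Omega_{2\eps},\cL)$ is injective for small $\eps$. Lemma \ref{lem:artin}(2) then shows that $H^k_T(X,\cL)\to H^k_T(X,\cB)$ is injective for $k\leq n$. This gives (c).

Let $j:X-S\hookrightarrow X$ be the inclusion. In the exact sequence
\[
\cH^k(i^!\cL)_y\longrightarrow\cH^k(\cL)_y\longrightarrow\cH^k(Rj_*j^{-1}\cL)_y,
\]
the last term is finite dimensional, since $j^{-1}\cL\simeq j^{-1}\DR(\cM_{\min})$ near $y$. The first term is finite dimensional for $k\leq c$, by (c). So (a) holds. All this applies to $E^\vee$ as well, and \S\ref{subsec:duality} gives (b). Thus (a), (b) and (c) hold for $\omega^o$, both for $E$ and for $E^\vee$.

\subsection{}
It remains to treat $\omega$. Let $\Omega=\{|x|<r\}$ be a small ball centred at $y$, and put $\phi=-\log(r^2-|x|^2)$. For $\omega'$ equal to $\omega^o$, $\omega$ or $\omega^o+\omega$, denote by $C(\Omega,\omega')$ the $L^2$ complex on $\Omega\cap U$ for $\omega'+dd^c\phi$ and $e^{-2n\phi}h$. Sections of $\cL^\bullet_{(2)}(E,\omega')$ near $\ov\Omega$ restrict to elements of this complex, and its elements are sections on $\Omega$. So the inductive limit of its cohomology, as $r\to0$, is the stalk at $y$.

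Apply lemma \ref{lem:limit} with $(\omega_\infty,\Theta)$ equal to $(\omega^o+dd^c\phi,\omega)$, and then to $(\omega+dd^c\phi,\omega^o)$. We get an isomorphism and a surjection
\[
H^k(C(\Omega,\omega^o))\xleftarrow{\ \sim\ }H^k(C(\Omega,\omega^o+\omega))\longrightarrow H^k(C(\Omega,\omega)).
\]
They commute with restriction to smaller balls. By (A2) and lemma \ref{lem:limit}(1), they preserve the classes of closed sections of $\cA$ defined near $\ov\Omega$. In the limit we obtain surjections
\[
\cH^k\bigl(\cL^\bullet_{(2)}(E,\omega^o)\bigr)_y\longrightarrow\cH^k\bigl(\cL^\bullet_{(2)}(E,\omega)\bigr)_y
\]
which are compatible with the maps from $\cH^k(\cA)_y$. By \S\ref{subsec:modelcase}, conditions (a) and (b) hold for $\omega$, both for $E$ and for $E^\vee$. By \S\ref{subsec:duality}, so does (c).

Hence \eqref{eq:star} holds near $y$ for the four complexes, which contradicts $y\in\Xi$. So $\Xi$ is empty, and theorem \ref{th:poincare} follows from \S\ref{subsec:AB}.\hfill\qed

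\end{document}
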